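\documentclass[letterpaper,leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\advance\textwidth by 2.5cm
\advance\oddsidemargin by -1.3cm \advance\evensidemargin by -1.3cm
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\big\langle\!\big\langle #1\big\rangle\!\big\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Invariant measures in $\R^2$ without damping]{Invariant measures for the stochastic Navier-Stokes equations in $\R^2$ without damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
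We prove that the stochastic Navier-Stokes equations in the whole plane have invariant measures when no damping is present. The result covers every additive noise of trace class, a class of multiplicative noises, and deterministic forces of any size and any resultant. The invariant measure is never unique, and the invariant measures of the damped equations converge, along subsequences, to invariant measures of the undamped one. The missing Poincar\'e inequality is replaced by an estimate of the time averaged local energy in terms of the time averaged enstrophy.
\end{abstract}

\maketitle

\section{Introduction}
A viscous incompressible fluid which fills the plane and is driven by a deterministic and a random force obeys the system
\begin{equation}\label{ini}
\begin{cases}
dv+[-\nu\Delta v+\gamma v+(v\cdot\nabla)v+\nabla p]\,dt=f\,dt+G(v)\,dw,\\
\divv v=0,
\end{cases}
\end{equation}
for $t\ge0$ and $x\in\R^2$. Here $v$ is the velocity, $p$ the pressure, $\nu>0$ the viscosity, $\gamma\ge 0$ a damping coefficient and $w$ a cylindrical Wiener process. This paper is about the Navier-Stokes equations proper, that is $\gamma=0$.

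In unbounded planar domains, invariant measures have been constructed in two situations. Domains where the Poincar\'e inequality holds were treated by Brze\'zniak and Li \cite{BL} and by Brze\'zniak, Motyl and Ondrej\'at \cite{BMO}. The whole plane with $\gamma>0$ was treated by Brze\'zniak and Ferrario \cite{BF}. The later results on uniqueness and mixing in $\R^2$, see Nersesyan and Zhao \cite{NZ} and, for an anisotropic model, Liang \cite{Li}, also need $\gamma>0$. In all these works the energy balance controls the $L^2$ norm of $v$. For $\gamma=0$ in $\R^2$ it controls at best the $L^2$ norm of $\nabla v$, and in two dimensions this gives no bound for $v$ on any bounded set. If $\int f\,dx\neq0$, even the bound for $\nabla v$ is in doubt, since it fails for the Stokes system. To our knowledge the existence of an invariant measure has remained open in this case.

We settle this question. Equation \eqref{ini} defines a Markov semigroup on the space of sums of a field of finite energy and a field with finite Dirichlet integral. For $\gamma=0$ we show that the time averaged laws of every finite energy solution accumulate at invariant measures, and that there are infinitely many linearly independent invariant measures (Theorem \ref{th:main}). We also show that the invariant measures of the damped equations are tight as $\gamma\to0$ and that their limit points are invariant for $\gamma=0$ (Theorem \ref{th:limit}). No smallness or symmetry is assumed. Everything rests on the following substitute for the Poincar\'e inequality, which holds along finite energy solutions for all large $T$, with $C$ independent of $T$:
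\begin{equation}\label{poinc}
\E\int_0^T\!\!\int_{|x|<1}|v|^2\,dx\,dt\le C\Big(T+\E\int_0^T\|\nabla v\|_{L^2}^2\,dt+\sup_{t\le T}\E\|v(t)\|_{L^2}^2\Big).
\end{equation}

The scheme of the proof is the one of \cite{BF}. The weak topology method of Maslowski and Seidler \cite{MS} reduces the problem to a bound in probability for time averages. That bound is obtained pathwise, after subtracting an Ornstein-Uhlenbeck process with an adjustable damping $\alpha$, a device which goes back to Flandoli \cite{Fl}. In \cite{BF} the subtraction replaces the It\^o formula because the noise is rough, and $\alpha$ is large. Here it replaces the It\^o formula because our functional is only Lipschitz, and we use one process for each length scale $\ell$, with $\alpha=1/\ell$. The functional is the new ingredient (Lemma \ref{lem:mor}). It measures the winding of the vorticity around the origin, and is in the spirit of the multipliers of Morawetz \cite{Mo} and of Lions and Perthame \cite{LP}.

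The closest earlier results to \eqref{poinc} concern steady deterministic flows. Building on \cite{GW,Am,KPR}, Guillod, Korobkov and Ren \cite{GKR} bounded the difference of two circular means of a steady solution by its Dirichlet integral, and so obtained steady solutions in $\R^2$ for every compactly supported force; see also \cite{KZ}. The proof in \cite{GKR} uses maximum principles and the level sets of the Bernoulli pressure, which are not available for \eqref{ini}. From the steady theory we borrow the use of circular means, which is due to Gilbarg and Weinberger \cite{GW}.

Section 2 contains the functional setting, the assumptions, two approximation and compactness lemmas, and the definitions. Section 3 deals with well-posedness and with invariant measures for $\gamma=0$. Section 4 deals with the limit of vanishing damping.

\section{Mathematical framework}

\subsection{Spaces and operators}
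We write $\|\cdot\|$ for the norm of $L^2(\R^2)$, $B_r=\{|x|<r\}$, $a\wedge b=a_1b_2-a_2b_1$ and $\curl v=\partial_1v_2-\partial_2v_1$. The Leray projector is $\mathcal P=I+\nabla(-\Delta)^{-1}\divv$. We fix a radial $\rho\in C_c^\infty(B_1)$ with $\rho\ge0$ and $\int\rho=1$, and a cut-off $\eta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. The circular means of $v\in H^1_{\rm loc}$ are
\[
M_v(r)=\frac1{2\pi}\int_0^{2\pi}v(r\cos\theta,r\sin\theta)\,d\theta .
\]
With $\kappa(x)=(1+|x|^2)^{-5/8}$, we use four separable Hilbert spaces of vector fields:
\begin{align*}
H&=\{v\in L^2:\divv v=0\},&&\text{with norm }\|v\|,\\
V&=\{v\in H^1_{\rm loc}:\divv v=0,\ \nabla v\in L^2\},&&\|v\|_V^2=|M_v(1)|^2+\|\nabla v\|^2,\\
X&=H+V,&&\|v\|_X^2=\inf_{v=a+b}\big(\|a\|^2+\|b\|_V^2\big),\\
H_\kappa&=\{v:\kappa v\in L^2,\ \divv v=0\},&&\|v\|_\kappa=\|\kappa v\|.
\end{align*}
The constant fields belong to $V$.

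Put $\lambda(x)=(2+|x|)\log(2+|x|)$. For $v\in V$, $g\in H^1(\R^2)$ and $r\ge1$ we have
\begin{align}
|M_v(r)-M_v(1)|&\le(\log r)^{1/2}\|\nabla v\|,\label{log}\\
\|v/\lambda\|&\le C\|v\|_V,\label{hardy}\\
|M_g(r)|^2&\le r^{-1}\|g\|\,\|\nabla g\|.\label{trace}
\end{align}
The first is the Cauchy-Schwarz inequality. The second is Leray's inequality; it follows from the Poincar\'e and trace inequalities in $B_1$ and the one dimensional Hardy inequality in the variable $\log|x|$. The third is obtained by integrating $\partial_r|g|^2$ from $r$ to $\infty$. From \eqref{hardy} and the Ladyzhenskaya inequality in $B_R$ we get, for $R\ge2$,
\begin{equation}\label{balls}
\|v\|_{L^2(B_R)}\le CR\log R\,\|v\|_V,\qquad \|v\|_{L^4(B_R)}\le CR^{1/2}\log R\,\|v\|_V,
\end{equation}
and, summing over dyadic $R$,
\begin{equation}\label{weights}
\|\kappa v\|_{H^1}+\big\|(1+|x|)^{-1}v\big\|_{L^4}\le C\|v\|_V .
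\end{equation}
Thus $X\subset H_\kappa$ continuously. Since $\kappa\lambda\to0$ at infinity, \eqref{hardy} and the Rellich theorem show that the embedding $V\subset H_\kappa$ is compact. The functions $\|v\|$, $\|\nabla v\|$, $\|v\|_V$ and $\|v\|_X$, extended by $+\infty$, are lower semicontinuous on $H_\kappa$. In particular the Borel sets of $H$, $V$ and $X$ are the traces of those of $H_\kappa$.

For $a,b\in V$ we set
\[
\Pi(a,b)=\mathcal K*\sum_{i,j}\partial_ia_j\,\partial_jb_i,\qquad \mathcal K(x)=-\frac{x}{2\pi|x|^2}.
\]
This is a gradient field, bilinear and symmetric in $(a,b)$. The pressure gradient in \eqref{ini} is $\Pi(v,v)$. For $v\in H\cap V$ we have $(v\cdot\nabla)v+\Pi(v,v)=\mathcal P(v\cdot\nabla)v$.

\begin{lemma}
For all $a,b\in V$,
\begin{align}
\|\Pi(a,b)\|+\int_{\R^2}\frac{|\Pi(a,b)|}{|x|}\,dx&\le C\|\nabla a\|\,\|\nabla b\|,\label{P1}\\
\|\kappa\,\Pi(a,b)\|_{L^{4/3}}&\le C\|\kappa a\|_{L^4}\|\nabla b\|.\label{P2}
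\end{align}
\end{lemma}
\begin{proof}
The function $h=\sum_j\nabla a_j\cdot\partial_jb$ is a sum of products of a curl free and a divergence free $L^2$ field. By the theorem of Coifman, Lions, Meyer and Semmes \cite{CLMS}, its norm in the Hardy space $\mathcal H^1(\R^2)$ is at most $C\|\nabla a\|\|\nabla b\|$. Convolution with $\mathcal K$ maps $\mathcal H^1$ into $L^2$, and second order Riesz transforms map $\mathcal H^1$ into $L^1$, see \cite[Ch.~III]{St}. Hence $\|\Pi\|+\|\nabla\Pi\|_{L^1}\le C\|\nabla a\|\|\nabla b\|$. On almost every ray from the origin we have $\int_0^\infty|\Pi|\,dr\le\int_0^\infty r|\partial_r\Pi|\,dr$, and \eqref{P1} follows.

Let $g=(a\cdot\nabla)b$, so that $\divv g=h$ and $\|\kappa g\|_{L^{4/3}}\le\|\kappa a\|_{L^4}\|\nabla b\|$. The weight $\kappa^{4/3}\simeq(1+|x|)^{-5/3}$ is in the Muckenhoupt class $A_{4/3}$. Therefore $\mathcal T=\nabla(-\Delta)^{-1}\divv$ is bounded in $L^{4/3}(\kappa^{4/3}dx)$, see \cite[Ch.~V]{St}. With $\eta_R=\eta(\cdot/R)$,
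\[
\mathcal T(\eta_Rg)=\mathcal K*(\eta_Rh)+\mathcal K*(\nabla\eta_R\cdot g).
\]
On bounded sets the last term is $O(R^{-2}\|g\|_{L^1(B_{2R})})$, which is $O(R^{-1}\log R)$ by \eqref{balls}. Letting $R\to\infty$ we find $\mathcal Tg=\Pi(a,b)$, and \eqref{P2} follows.
\end{proof}

Let $w$ be a cylindrical Wiener process on a separable Hilbert space $Y$, defined on a stochastic basis $(\Omega,\mathbb F,\{\mathbb F_t\}_{t\ge0},\mathbb P)$ satisfying the usual conditions. Let $G$ map $X$ into the Hilbert-Schmidt operators from $Y$ to $H$. The following assumptions are in force throughout.
\begin{enumerate}
\item[{\bf(F)}] $f=f_0+\divv F$ does not depend on time, $\lambda f_0\in L^2$ and $F\in L^2$.
\item[{\bf(G1)}] $K:=\sup_{v\in X}\|G(v)\|_{HS}<\infty$.
\item[{\bf(G2)}] $\|G(v)-G(v')\|_{HS}\le L_G\|v-v'\|_\kappa$ for all $v,v'\in X$.
\end{enumerate}
Every constant Hilbert-Schmidt operator is admissible. So is $G(v)e_j=\mathcal P(\sigma_j\,g(v))$, where $\{e_j\}$ is an orthonormal basis of $Y$, $g:\R^2\to\R^2$ is bounded and Lipschitz, and $\sum_j\sigma_j^2\le C\kappa^2$. Since $1/\lambda\in L^2$, we have $f_0\in L^1$. By \eqref{hardy},
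\begin{equation}\label{fV}
|\langle f,v\rangle|\le C\|v\|_V,\qquad v\in H\cap V .
\end{equation}
From now on $C$ may depend on $f$, $K$ and $L_G$. Any other dependence is displayed.

\subsection{Abstract formulation}
A rescaling of time and velocity reduces the problem to $\nu=1$. We take $\gamma\in[0,1]$ and write \eqref{ini} as
\begin{equation}\label{sns}
dv+[-\Delta v+\gamma v+(v\cdot\nabla)v+\Pi(v,v)]\,dt=\mathcal Pf\,dt+G(v)\,dw,\qquad v(0)=v_0 .
\end{equation}

\begin{definition}
A solution of \eqref{sns} with $v_0\in X$ is an adapted process $v$ such that, almost surely,
\[
v\in C([0,T];H_\kappa)\cap L^\infty(0,T;X)\cap L^2(0,T;V)\quad\text{for all }T>0,
\]
and the time integrated form of \eqref{sns} holds for all $t\ge0$ in the sense of distributions on $\R^2$.
\end{definition}

We shall use the classical finite energy theory, see \cite{MeSr} and \cite[Ch.~5]{LR}. Let $U\in\R^2$ with $\gamma U=0$, and let $v_0\in U+H$. Then \eqref{sns} has exactly one solution such that $y=v-U$ has paths in $C([0,T];H)\cap L^2(0,T;H^1)$, and it is a Markov process. (The constant $U$ only adds the skew-symmetric term $(U\cdot\nabla)y$ to the equation for $y$.) The It\^o formula for $\|y\|^2$ is valid and gives
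\begin{multline}\label{energy}
\E\|y(t)\|^2+2\E\int_0^t\big(\|\nabla v\|^2+\gamma\|y\|^2\big)ds\\
=\E\|y(0)\|^2+\E\int_0^t\big(2\langle f,y\rangle+\|G(v)\|_{HS}^2\big)ds,
\end{multline}
with $\E\int_0^t\|y\|_{H^1}^2ds<\infty$. The same holds for $\mathbb F_0$-measurable data with $\E\|y(0)\|^2<\infty$.

\subsection{Approximation and compactness results}

\begin{lemma}\label{lem:app}
For every $v\in X$ there are $v_n\in H$ with $\|v_n\|_X\le C(1+\|v\|_X)$ and $v_n\to v$ in $H_\kappa$.
\end{lemma}
\begin{proof}
It suffices to consider $v\in V$. Let $c$ be the mean of $v$ on $B_{2n}$. Write $v-c=\nabla^\perp\psi$, where $\psi$ has mean zero on $B_{2n}$, and $c=\nabla^\perp\psi_c$ with $\psi_c$ linear. Let $\eta_0$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
\[
v_n=\nabla^\perp\big(\eta(x/n)\psi\big)+\nabla^\perp\big(\eta_0(j^{-1}\log|x|)\psi_c\big).
\]
By the Poincar\'e inequality in $B_{2n}$, used twice, the gradient of the first term has $L^2$ norm at most $C\|\nabla v\|$. For the second term this norm is at most $C|c|j^{-1/2}$. If $j=j(n)$ is large, then $v_n\in H\cap V$, $v_n=v$ on $B_n$ and $\|v_n\|_V\le C\|v\|_V+1$. By \eqref{hardy}, $\|v_n-v\|_\kappa\le C\|v_n-v\|_V\sup_{|x|\ge n}\kappa\lambda\to0$.
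\end{proof}

Let $SC_b(V_{\rm w})$ be the set of bounded, sequentially weakly continuous functions on $V$. For probability measures on $V$ we write $\mu_j\Rightarrow\mu$ if $\int\psi\,d\mu_j\to\int\psi\,d\mu$ for all $\psi\in SC_b(V_{\rm w})$. The next lemma is the part of the method of \cite{MS} that we need.

\begin{lemma}\label{lem:comp}
If $\sup_j\int\|v\|_V^2\,d\mu_j<\infty$, then along a subsequence $\mu_j\Rightarrow\mu$ for some probability measure $\mu$ on $V$. Along this subsequence $\int\Psi\,d\mu\le\liminf_j\int\Psi\,d\mu_j$ when $\Psi(v)$ is one of $\|v\|^2$, $\|\nabla v\|^2$, $\|v\|_V^2$, and also when $\Psi\ge0$ is sequentially weakly continuous on $V$.
\end{lemma}
\begin{proof}
The ball $\{\|v\|_V\le\Lambda\}$ is compact in $H_\kappa$, and on it the weak topology of $V$ coincides with the topology of $H_\kappa$. By the Prokhorov theorem a subsequence converges to some $\mu$ against $C_b(H_\kappa)$. Lower semicontinuity gives the inequality for the three quadratic functions, and so $\mu(V)=1$. By the Tietze theorem, $\psi\in SC_b(V_{\rm w})$ agrees on the ball with some $\psi_\Lambda\in C_b(H_\kappa)$ having the same bound. The integrals of $\psi-\psi_\Lambda$ against $\mu_j$ and $\mu$ are $O(\Lambda^{-2})$, uniformly in $j$. Hence $\mu_j\Rightarrow\mu$. The last claim follows by truncating $\Psi$.
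\end{proof}

\subsection{Invariant measures}
Theorem \ref{th:wp} below gives a unique solution $v(t;v_0)$ for each $v_0\in X$. For bounded Borel $\phi:X\to\R$ we put
\[
P_t^\gamma\phi(v_0)=\E\,\phi(v(t;v_0)),\qquad P_t=P^0_t .
\]
Let $\mathcal C$ be the class of bounded functions on $X$ whose restriction to each ball of $X$ is continuous for the norm $\|\cdot\|_\kappa$. It contains $C_b(H_\kappa)$, so it determines Borel measures on $X$. Since $V\subset H_\kappa$ is compact,
\begin{equation}\label{restr}
\phi\in\mathcal C\quad\Longrightarrow\quad\phi|_V\in SC_b(V_{\rm w}).
\end{equation}
A Borel probability measure $\mu$ on $X$ is invariant for \eqref{sns} if $\int P^\gamma_t\phi\,d\mu=\int\phi\,d\mu$ for all $t\ge0$ and all bounded Borel $\phi$. It is enough to check this for $\phi$ bounded and Lipschitz on $H_\kappa$.

\section{Invariant measures for $\gamma=0$}
We first state that $X$ is a suitable phase space.

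\begin{theorem}\label{th:wp}
For every $\gamma\in[0,1]$ and $v_0\in X$ equation \eqref{sns} has a unique solution. If $\|v_0\|_X\le\Lambda$, then
\begin{equation}\label{apriori}
\E\Big[\sup_{t\le T}\|v(t)\|_X^2+\int_0^T\|v\|_V^2\,dt\Big]\le C(T,\Lambda).
\end{equation}
Moreover:
\begin{enumerate}
\item[i)] Let $v_n,v_n'$ be solutions with dampings $\gamma_n,\gamma_n'$ and with data bounded in $X$. If $\|v_n(0)-v_n'(0)\|_\kappa+|\gamma_n-\gamma_n'|\to0$, then $v_n-v_n'\to0$ in probability in $C([0,T];H_\kappa)$.
\item[ii)] $\{P_t^\gamma\}_{t\ge0}$ is a Markov semigroup on $X$ and $P^\gamma_t\mathcal C\subset\mathcal C$.
\end{enumerate}
\end{theorem}

Here is the main result. Finite energy data correspond to $U=0$.

\begin{theorem}\label{th:main}
Let $\gamma=0$ and assume {\bf(F)}, {\bf(G1)}, {\bf(G2)}. For $U\in\R^2$ and $v_0\in U+H$ set
\[
\mu_T=\frac1T\int_0^T\mathbb P\big(v(t;v_0)\in\cdot\,\big)\,dt .
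\]
Every sequence $T_j\to\infty$ has a subsequence along which $\mu_{T_j}\Rightarrow\mu$, where $\mu$ is an invariant measure for \eqref{sns} with $\mu(V)=1$. It satisfies
\begin{equation}\label{moments}
\int\|\nabla v\|^2\,d\mu\le C(1+|U|),\qquad\int\Big||M_v(1)|^2-|U|^2\Big|\,d\mu\le C(1+|U|)^{3/2},
\end{equation}
and $\lim_{r\to\infty}|M_v(r)|$ exists and is finite for $\mu$-almost every $v$. Equation \eqref{sns} has infinitely many linearly independent invariant measures.
\end{theorem}

The proof has two ingredients: the Feller property in Theorem \ref{th:wp}, and a bound for $\int\|v\|_V^2\,d\mu_T$ which is uniform in $T$. We establish them in this order.

\subsection{Well-posedness and the Feller property}
In this subsection we prove Theorem \ref{th:wp}.

\smallskip
\emph{The bound \eqref{apriori} for $v_0\in H$.} We split the datum, as in \cite{GP}. Write $v_0=a_0+b_0$ with $\|a_0\|^2+\|b_0\|_V^2\le\Lambda^2$; then $b_0\in H\cap V$. Let $b$ be the finite energy solution of \eqref{sns} with $f=0$, $G=0$ and datum $b_0$. The enstrophy inequality gives $\|\nabla b(t)\|\le\Lambda$. Let $m(t)=\int\rho\,b(t)\,dx$. By the Poincar\'e inequality in $B_1$, $\|b\|_V$ is comparable with $|m|+\|\nabla b\|$. Testing the equation with $\rho$ and using \eqref{P1} we get
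\[
|m'|\le C(1+\Lambda)(|m|+\Lambda).
\]
Hence $\sup_{t\le T}\|b(t)\|_V\le C(T,\Lambda)$. The It\^o formula for $a=v-b$ gives
\[
d\|a\|^2+2\|\nabla a\|^2dt\le\big(2|\langle(a\cdot\nabla)b,a\rangle|+2\langle f,a\rangle+K^2\big)dt+2\langle a,G(v)\,dw\rangle .
\]
Here $|\langle(a\cdot\nabla)b,a\rangle|\le C\Lambda\|a\|\|\nabla a\|$. By the Burkholder-Davis-Gundy and Gronwall inequalities,
\[
\E\Big[\sup_{t\le T}\|a\|^2+\int_0^T\|\nabla a\|^2dt\Big]\le C(T,\Lambda).
\]
Since $\|a\|_V\le C\|a\|_{H^1}$, this proves \eqref{apriori} for finite energy solutions.

\smallskip
\emph{Stability.} Let $v,v'$ be any two solutions, with dampings $\gamma,\gamma'$. The difference $e=v-v'$ solves
\begin{multline*}
de+\big[-\Delta e+\gamma e+(\gamma-\gamma')v'+(v\cdot\nabla)e+(e\cdot\nabla)v'+\Pi(e,v+v')\big]dt\\=[G(v)-G(v')]\,dw .
\end{multline*}
We estimate $\xi=\kappa e$; Muckenhoupt weights are used for the pressure in \cite{NZ} as well. By \eqref{weights} the paths of $\xi$, $\kappa v$ and $\kappa v'$ lie in $C([0,T];L^2)\cap L^2(0,T;H^1)$, hence in $L^4(0,T;L^4)$. By the H\"older inequality and \eqref{P2}, the drift of $\xi$ lies in $L^2(0,T;H^{-1})+L^{4/3}(0,T;L^{4/3})$. So the It\^o formula for $\|\xi\|^2$ holds, as one sees by mollifying in $x$. Using $|\nabla\kappa|\le C\kappa/(1+|x|)$, \eqref{weights}, \eqref{P2} and $\|\xi\|_{L^4}^2\le C\|\xi\|\|\nabla\xi\|$, we find
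\begin{gather*}
\langle\kappa\Delta e,\xi\rangle=-\|\nabla\xi\|^2+\int|\nabla\kappa|^2|e|^2dx\le-\|\nabla\xi\|^2+C\|\xi\|^2,\\
|\langle\kappa(v\cdot\nabla)e,\xi\rangle|=\Big|\int\frac{v\cdot\nabla\kappa}{\kappa}|\xi|^2dx\Big|\le C\|v\|_V\|\xi\|\,\|\xi\|_{H^1},\\
|\langle\kappa(e\cdot\nabla)v'+\kappa\Pi(e,v+v'),\xi\rangle|\le C(\|\nabla v\|+\|\nabla v'\|)\|\xi\|\,\|\nabla\xi\|,\\
2|\gamma-\gamma'|\,|\langle\kappa v',\xi\rangle|\le|\gamma-\gamma'|^2+C\|v'\|_V^2\|\xi\|^2 .
\end{gather*}
By {\bf(G2)} the It\^o correction is at most $L_G^2\|\xi\|^2$. Following Schmalfuss \cite{Sc}, let
\[
\beta(t)=C\int_0^t\big(1+\|v\|_V^2+\|v'\|_V^2\big)ds
\]
with $C$ large. Then $\exp(-\beta(t))\|\xi(t)\|^2+(T-t)|\gamma-\gamma'|^2$ is a nonnegative local supermartingale on $[0,T]$. The maximal inequality gives, for $\delta>0$,
\begin{equation}\label{stab}
\mathbb P\Big(\sup_{t\le T}\|v-v'\|_\kappa^2>\delta\exp\beta(T)\Big)\le\frac{\|v(0)-v'(0)\|_\kappa^2+T|\gamma-\gamma'|^2}{\delta}.
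\end{equation}
This proves uniqueness. It also proves i) for solutions which satisfy \eqref{apriori}, because then $\beta(T)$ is bounded in probability.

\smallskip
\emph{Existence.} Approximate $v_0\in X$ as in Lemma \ref{lem:app}. By \eqref{apriori} and \eqref{stab}, the corresponding finite energy solutions $v_n$ converge in probability in $C([0,T];H_\kappa)$ to an adapted process $v$. It satisfies \eqref{apriori}, by lower semicontinuity and the Fatou lemma. The linear terms, the term $\divv(v_n\otimes v_n)$ and the stochastic integral pass to the limit. So does the pressure, since by \eqref{P2}
\[
\|\kappa\,\Pi(v_n-v,v_n+v)\|_{L^{4/3}}\le C\|v_n-v\|_\kappa^{1/2}\big(\|v_n\|_V+\|v\|_V\big)^{3/2}.
\]
Thus $v$ is a solution, and \eqref{apriori} and i) hold in general.

\smallskip
\emph{Proof of} ii). Let $\phi\in\mathcal C$, and let $v_n(0)$ be bounded in $X$ and converge to $v(0)$ in $H_\kappa$. By i), every subsequence has a further subsequence along which $v_n(t)\to v(t)$ in $H_\kappa$ almost surely. Along it, for each $\Lambda$,
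\[
1_{\{\|v_n(t)\|_X\le\Lambda\}}\,|\phi(v_n(t))-\phi(v(t))|\to0\quad\text{almost surely.}
\]
By \eqref{apriori} we conclude that $\phi(v_n(t))\to\phi(v(t))$ in $L^1(\Omega)$. Hence $P_t^\gamma\phi\in\mathcal C$. The identity $\E[\phi(v(t+s))|\mathbb F_t]=P_s^\gamma\phi(v(t))$ holds for $v_0\in H$. It extends to $v_0\in X$ by Lemma \ref{lem:app} and the convergence just proved, applied to $\phi$ and to $P_s^\gamma\phi$. A monotone class argument extends this identity, and the measurability of $P_t^\gamma\phi$, to all bounded Borel $\phi$. \qed

\subsection{Boundedness in probability}
We want to compare $|M_v(1)|$ with $|M_v(r)|$ for large $r$, without the logarithmic loss of \eqref{log}. The first lemma identifies the only term which the Dirichlet integral does not control.

\begin{lemma}\label{lem:mean}
Let $u$ be a $C^1$ divergence free field and $\zeta=\curl u$. For $0<r_1<r_2$,
\[
\osc_{[r_1,r_2]}|M_u|^2\le\int_{r_1<|x|<r_2}\Big(|\zeta|\,\frac{|x\wedge u|}{|x|^2}+|\nabla u|^2\Big)dx .
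\]
\end{lemma}
\begin{proof}
Let $e_\theta=(-\sin\theta,\cos\theta)$. From $\divv u=0$ we get
\[
\partial_ru_1=-\zeta\sin\theta-r^{-1}\partial_\theta u_2,\qquad \partial_ru_2=\zeta\cos\theta+r^{-1}\partial_\theta u_1 .
\]
Hence $M_u'(r)=\frac1{2\pi}\int_0^{2\pi}\zeta e_\theta\,d\theta$, as in \cite{GW}, and
\[
\frac d{dr}|M_u|^2=\frac1\pi\int_0^{2\pi}\zeta\,u\cdot e_\theta\,d\theta-\frac1\pi\int_0^{2\pi}\zeta\,(u-M_u)\cdot e_\theta\,d\theta .
\]
We have $u\cdot e_\theta=(x\wedge u)/r$. By the Wirtinger inequality and $|\zeta|\le\sqrt2|\nabla u|$, the last term has modulus at most $r\int_0^{2\pi}|\nabla u|^2d\theta$. Now integrate in $r$.
\end{proof}

The quantity $(x\wedge u)/|x|^2$ is the angular velocity of a fluid particle around the origin. A particle cannot keep winding unless it is accelerated, and it carries its vorticity with it. The next lemma makes this quantitative. It does not assume that $u$ solves any equation.

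\begin{lemma}\label{lem:mor}
Let $u\in W^{1,1}(0,T;C^2(\overline{B_R}))$ be divergence free, $\zeta=\curl u$ and $a=\partial_tu+(u\cdot\nabla)u$. Let $0\le\chi\in C_c^1(B_R\setminus\{0\})$. Then, with an absolute constant $C$,
\begin{multline*}
\int_0^T\!\!\int\chi|\zeta|\frac{|x\wedge u|}{|x|^2}\,dx\,dt\le C\int\chi\big(|\zeta(0)|+|\zeta(T)|\big)dx\\
+C\int_0^T\!\!\int\Big[\chi\Big(\zeta^2+\frac{|a|}{|x|}+|\curl a|\Big)+|\nabla\chi|\,|u|\,|\zeta|\Big]dx\,dt .
\end{multline*}
\end{lemma}
\begin{proof}
Let $\mathsf D=\partial_t+u\cdot\nabla$ and, for $\delta>0$,
\[
s=\frac{x\cdot u}{|x|^2},\qquad q=\frac{x\wedge u}{|x|^2},\qquad h=(\zeta^2+\delta^2)^{1/2}.
\]
Since $\mathsf Dx=u$, $\mathsf Du=a$ and $\mathsf D\zeta=\curl a$, we have
\[
\mathsf Ds=q^2-s^2+\frac{x\cdot a}{|x|^2},\qquad\mathsf Dq=-2sq+\frac{x\wedge a}{|x|^2},\qquad|\mathsf Dh|\le|\curl a| .
\]
Consider the function, smooth for $h>0$,
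\[
\Phi(s,q,h)=h\arctan\frac s\sigma,\qquad\sigma=(q^2+h^2)^{1/2}.
\]
Its derivatives are
\[
\partial_s\Phi=\frac{h\sigma}{s^2+\sigma^2},\qquad\partial_q\Phi=-\frac{hsq}{\sigma(s^2+\sigma^2)},\qquad\partial_h\Phi=\arctan\frac s\sigma-\frac{h^2s}{\sigma(s^2+\sigma^2)} .
\]
Hence $|\Phi|\le2h$, $|\partial_s\Phi|\le1$, $|\partial_q\Phi|\le1$ and $|\partial_h\Phi|\le3$. Substituting $q^2=\sigma^2-h^2$ we find
\[
(q^2-s^2)\partial_s\Phi-2sq\,\partial_q\Phi=h\sigma-\frac{h^3}{\sigma}\,\frac{\sigma^2+2s^2}{\sigma^2+s^2}\ge h|q|-2h^2 .
\]
Therefore
\[
h|q|\le\mathsf D\Phi+2h^2+2\frac{|a|}{|x|}+3|\curl a| .
\]
Multiply by $\chi$ and integrate. As $\divv u=0$,
\[
\int\chi\,\mathsf D\Phi\,dx=\frac d{dt}\int\chi\Phi\,dx-\int\Phi\,u\cdot\nabla\chi\,dx .
\]
It remains to use $|\Phi|\le2h$ and to let $\delta\to0$.
\end{proof}

We shall apply these lemmas on a sequence of very wide annuli. Let
\[
L_0=2^{10},\qquad L_{k+1}=L_k^{11/10},\qquad O_k(v)=\osc_{[L_{k+2},L_{k+3}]}|M_v|^2,
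\]
and notice that $L_{k+1}\ge2L_k$. For a process $\Psi$ on $[0,T]$ we write $\av\Psi=\frac1T\int_0^T\E\Psi(t)\,dt$.

\begin{proposition}\label{pro:key}
Let $U\in\R^2$, $\gamma U=0$, $T\ge L_0$ and $\gamma T\le1$. Let $v=U+y$ solve \eqref{sns} with $\E\|y(0)\|^2<\infty$, and set
\[
\Gamma=1+\av{\|\nabla v\|^2}+\frac1T\sup_{t\le T}\E\|y(t)\|^2 .
\]
Then, with $C$ depending only on $f$ and $K$,
\begin{gather}
\av{\|v\|_V^2}\le C\big(|U|^2+\Gamma\big),\label{key1}\\
\av{\big||M_v(1)|^2-|U|^2\big|}+\sum_{k:\,L_k\le T}\av{O_k(v)}\le C\big(\Gamma+|U|\,\Gamma^{1/2}\big).\label{key2}
\end{gather}
\end{proposition}
For $U=0$, \eqref{key1} and \eqref{hardy} give \eqref{poinc}.

\begin{proof}
Write $D=\|\nabla v\|$, $N=\|v\|_V$, $\Pi=\Pi(v,v)$ and $\mathcal N=\av{N^2}$. Both $\Gamma$ and $\mathcal N$ are finite. In Steps 1--4 we fix $k$ with $L_k\le T$. No constant depends on $k$.

\smallskip
\emph{Step 1: localization and smoothing.} Put
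\[
\ell=L_k,\qquad R=L_{k+4}=\ell^{1.4641},\qquad\eps_k=R\,\ell^{-3/2}\log\ell=\ell^{-0.0359}\log\ell .
\]
Then $\sum_k\eps_k<\infty$ and $\ell^{-1/2}\le\ell^{-1/20}\log\ell\le\eps_k$.

Fix a smooth $\chi_0$ with values in $[0,1]$, compactly supported in $(1.1,1.1^4)$ and equal to $1$ on $[1.1^2,1.1^3]$. Let $\chi(x)=\chi_0(\log|x|/\log\ell)$. Then $\chi=1$ for $L_{k+2}\le|x|\le L_{k+3}$, the support $S$ of $\chi$ lies in $\{2\ell\le|x|<R\}$, and
\[
|\nabla\chi|\le C/\lambda .
\]
The $\ell$-neighbourhood of $S$ lies in $A_k=\{L_k\le|x|<L_{k+5}\}$. Each point of the plane belongs to at most five of the sets $A_k$. We set
\[
D_k=\|\nabla v\|_{L^2(A_k)},\qquad N_k=\|v/\lambda\|_{L^2(A_k)},\qquad Q_k=\int_{A_k}\frac{|\Pi|}{|x|}\,dx .
\]
By \eqref{hardy} and \eqref{P1},
\begin{equation}\label{sum}
\sum_k\big(D_k^2+N_kD_k+Q_k\big)\le C\,ND .
\end{equation}
A bar denotes convolution with $\ell^{-2}\rho(\cdot/\ell)$. The weights $|x|$ and $\lambda$ vary by a bounded factor on balls of radius $\ell$ centred in $S$. Hence
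\begin{equation}\label{local}
\|\nabla\bar v\|_{L^2(S)}\le D_k,\qquad\|\bar v/\lambda\|_{L^2(S)}\le CN_k,\qquad\int_S\frac{|\bar\Pi|}{|x|}\,dx\le CQ_k .
\end{equation}

\smallskip
\emph{Step 2: the Ornstein-Uhlenbeck splitting.} Take $\alpha=1/\ell$ and
\[
z(t)=\int_0^te^{-\alpha(t-s)}G(v(s))\,dw(s),\qquad Z=\ell^{-1/2}\|z\| .
\]
By {\bf(G1)}, $\E Z(t)^2\le K^2/2$ for all $t$. In the equation for
\[
u=\bar v-\bar z
\]
the stochastic integrals cancel, so that $u\in W^{1,1}(0,T;C^2(\overline{B_R}))$ almost surely. Using $\gamma v=\gamma y$ we obtain
\begin{equation}\label{acc}
a:=\partial_tu+(u\cdot\nabla)u=-\bar\Pi-\divv\tau+g,
\end{equation}
where $\tau=\overline{v\otimes v}-\bar v\otimes\bar v$ and
\[
g=\Delta\bar v+\mathcal P\bar f+\alpha\bar z-\gamma\bar y-(\bar z\cdot\nabla)\bar v-(\bar v\cdot\nabla)\bar z+(\bar z\cdot\nabla)\bar z .
\]
The error terms below will be bounded by $C\eps_k\Theta$, where
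\[
\Theta=(1+N+Z)(1+D+Z)+T^{-1/2}\|y\| .
\]
By the Cauchy-Schwarz inequality,
\begin{equation}\label{Theta}
\av\Theta\le C(1+\mathcal N)^{1/2}\,\Gamma^{1/2}.
\end{equation}

\smallskip
\emph{Step 3: the terms in Lemma \ref{lem:mor}.} For $\tau$ we use the commutator estimate familiar from \cite{DL,CET}. The tensor $\tau$ does not change when a constant is subtracted from $v$. Given $x_0$, subtract the mean of $v$ on $x_0+B_\ell$. The Poincar\'e inequality on this ball gives
\[
|\nabla^j\tau(x_0)|\le C\ell^{-j}\int_{x_0+B_\ell}|\nabla v|^2\,dx,\qquad j=1,2 .
\]
Since $|x|\ge\ell$ on $S$, the Fubini theorem yields
\begin{equation}\label{tau}
\int_S\Big(\frac{|\divv\tau|}{|x|}+|\curl\divv\tau|\Big)dx\le CD_k^2 .
\end{equation}

To estimate $g$ we put $[g]=\int_{B_R}(\ell^{-1}|g|+|\nabla g|)\,dx$. The Young inequality, assumption {\bf(F)} and \eqref{balls} give, for $j=0,1,2$,
\begin{gather*}
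\|\nabla^{j+1}\bar v\|\le C\ell^{-j}D,\qquad\|\nabla^j\bar z\|\le C\ell^{1/2-j}Z,\qquad\|\nabla^j\bar y\|\le C\ell^{-j}\|y\|,\\
\|\nabla^j\mathcal P\bar f\|\le C\ell^{-1-j}\big(\|f_0\|_{L^1}+\|F\|\big),\qquad\|\bar v\|_{L^2(B_R)}\le CR(\log\ell)N .
\end{gather*}
By the Cauchy-Schwarz inequality on $B_R$,
\begin{gather*}
[\Delta\bar v]+[\mathcal P\bar f]\le CR\ell^{-2}(D+1),\qquad[\alpha\bar z]\le CR\ell^{-3/2}Z,\\
[\gamma\bar y]\le CR\ell^{-1}\gamma\|y\|\le CR\ell^{-3/2}\,T^{-1/2}\|y\|,\\
[(\bar z\cdot\nabla)\bar v]\le C\ell^{-1/2}DZ,\qquad[(\bar z\cdot\nabla)\bar z]\le C\ell^{-1}Z^2,\\
[(\bar v\cdot\nabla)\bar z]\le CR\ell^{-3/2}(\log\ell)NZ+C\ell^{-1/2}DZ .
\end{gather*}
In the second line we used $\ell\le T$ and $\gamma T\le1$. Thus $[g]\le C\eps_k\Theta$. Since $\curl\bar\Pi=0$, it follows from \eqref{local}, \eqref{acc} and \eqref{tau} that
\begin{equation}\label{e1}
\int\chi\Big(\frac{|a|}{|x|}+|\curl a|\Big)dx\le C\big(Q_k+D_k^2+\eps_k\Theta\big).
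\end{equation}

Let $\zeta=\curl u$. By \eqref{local} we have $\|\nabla u\|_{L^2(S)}\le D_k+C\ell^{-1/2}Z$ and $\|u/\lambda\|_{L^2(S)}\le CN_k+C\ell^{-1/2}Z$. As $N_k\le CN$ and $D_k\le D$, this gives
\begin{equation}\label{e2}
\int\big(\chi|\nabla u|^2+\chi\zeta^2+|\nabla\chi||u||\zeta|\big)dx\le C\big(D_k^2+N_kD_k+\eps_k\Theta\big).
\end{equation}
Finally, $\zeta=\curl(\bar y-\bar z)$ and $\ell\le T$. So for $t=0$ and $t=T$,
\begin{equation}\label{e3}
\frac1T\,\E\int\chi|\zeta(t)|\,dx\le\frac{CR}{T\ell}\,\E\big(\|y(t)\|+\ell^{1/2}Z(t)\big)\le C\eps_k\Gamma^{1/2}.
\end{equation}

\smallskip
\emph{Step 4: from $u$ to $v$.} We have $v-u=(v-\bar v)+\bar z$, with $\|v-\bar v\|\le\ell D$, $\|\nabla(v-\bar v)\|\le2D$ and $\|\bar z\|\|\nabla\bar z\|\le CZ^2$. Let $r\in[L_{k+2},L_{k+3}]$, so that $r\ge\ell^{11/10}$. Then \eqref{trace} and \eqref{log} give
\[
|M_v(r)-M_u(r)|\le C\ell^{-1/20}(D+Z),\qquad|M_v(r)|\le C(\log\ell)N .
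\]
Hence $O_k(v)\le O_k(u)+C\eps_k\Theta$. We bound $O_k(u)$ by Lemma \ref{lem:mean}, integrate in time, apply Lemma \ref{lem:mor} pathwise and take expectations. By \eqref{Theta} and \eqref{e1}--\eqref{e3},
\begin{equation}\label{block}
\av{O_k(v)}\le C\av{D_k^2+N_kD_k+Q_k}+C\eps_k(1+\mathcal N)^{1/2}\Gamma^{1/2}.
\end{equation}

\smallskip
\emph{Step 5: summation over the scales.} Let $n$ be the largest index with $L_n\le T$. By \eqref{sum}, \eqref{block} and the summability of $\eps_k$,
\[
\sum_{k\le n}\av{O_k(v)}\le C(1+\mathcal N)^{1/2}\Gamma^{1/2}.
\]
This sum controls the change of $|M_v|^2$ from $L_2$ to $L_{n+3}$. At the inner end, \eqref{log} gives $\big||M_v(1)|^2-|M_v(L_2)|^2\big|\le CND$. At the outer end $r=L_{n+3}>T$ we have $M_v(r)=U+M_y(r)$, and \eqref{trace} gives $\av{|M_y(r)|^2}\le T^{-1}\av{\|y\|D}\le\Gamma$. Therefore
\[
\av{\big||M_v(r)|^2-|U|^2\big|}\le\Gamma+2|U|\Gamma^{1/2}.
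\]
Denote by $J$ the left hand side of \eqref{key2}. We have proved that
\begin{equation}\label{J}
J\le C\Gamma+C\big(\mathcal N^{1/2}+|U|\big)\Gamma^{1/2}.
\end{equation}
By the definition of the norm of $V$ and the Young inequality,
\[
\mathcal N\le|U|^2+J+\Gamma\le\tfrac12\mathcal N+C\big(|U|^2+\Gamma\big).
\]
As $\mathcal N$ is finite, \eqref{key1} follows. Inserting it in \eqref{J} we get \eqref{key2}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Let $T\ge\max(L_0,\|v_0-U\|^2)$ and let $\Gamma$ be as in Proposition \ref{pro:key}. We have $\|y\|_V\le\|v\|_V+|U|$. So the energy balance \eqref{energy}, together with \eqref{fV} and \eqref{key1}, gives
\[
\Gamma\le C\Big(1+|U|+\av{\|v\|_V^2}^{1/2}\Big)\le C\big(1+|U|+\Gamma^{1/2}\big).
\]
Hence
\begin{equation}\label{Gamma}
\Gamma\le C(1+|U|),
\end{equation}
and \eqref{key1} shows that $\int\|v\|_V^2\,d\mu_T\le C(1+|U|^2)$, uniformly in $T$. By Lemma \ref{lem:comp}, $\mu_{T_j}\Rightarrow\mu$ along a subsequence.

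Let $\phi\in\mathcal C$ and $t\ge0$. By the semigroup property,
\[
\Big|\int P_t\phi\,d\mu_T-\int\phi\,d\mu_T\Big|\le\frac{2t}{T}\sup|\phi| .
\]
By Theorem \ref{th:wp} ii) and \eqref{restr}, the restrictions of $\phi$ and $P_t\phi$ to $V$ belong to $SC_b(V_{\rm w})$. We may thus pass to the limit, and $\mu$ is invariant.

The map $v\mapsto M_v$ is bounded from $V$ into $H^1(1,r)$, hence compact into $C([1,r])$, for every $r>1$. So $M_v(1)$ and each $O_k(v)$ are sequentially weakly continuous on $V$. Lemma \ref{lem:comp}, \eqref{key2} and \eqref{Gamma} now give \eqref{moments}. Applied to finite sums, they also give $\int\sum_kO_k(v)\,d\mu<\infty$. Whenever $\sum_kO_k(v)<\infty$, the function $|M_v(r)|$ has a finite limit as $r\to\infty$.

Finally, choose one such measure $\mu^U$ for each $U$. By \eqref{moments} and the Chebyshev inequality, for $|U|\ge1$,
\[
\mu^U\big(|M_v(1)|^2\ge\tfrac12|U|^2\big)\ge1-C|U|^{-1/2}.
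\]
Suppose that the invariant measures span a space of finite dimension. The probability measures $\mu^U$ then have bounded coordinates in a fixed basis, so the left hand side tends to $0$ as $|U|\to\infty$. This is a contradiction. \qed

\begin{remark}
The convection term is essential. Let $G=0$ and $f\in C_c^\infty$ with $\int f\,dx\ne0$. The solution $v(t)=\int_0^te^{s\Delta}\mathcal Pf\,ds$ of the Stokes system has $M_{v(t)}(1)=\frac{\log t}{8\pi}\int f\,dx+O(1)$ as $t\to\infty$, while $\Gamma=O(\log T)$. So \eqref{key1} fails for the Stokes system, and its time averages are not tight.
\end{remark}

\begin{remark}
If $\gamma=0$ and $\int f_0\,dx\neq0$, no invariant measure has finite mean energy. Indeed, let $\varphi\in C_c^\infty$ be divergence free and equal to a constant $c$ near the origin, and let $\varphi_R=\varphi(\cdot/R)$. If $\mu$ is invariant and $\int\|v\|^2d\mu<\infty$, testing \eqref{sns} with $\varphi_R$ gives
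\[
\langle f,\varphi_R\rangle=-\int\big(\langle v,\Delta\varphi_R\rangle+\langle v\otimes v,\nabla\varphi_R\rangle\big)\,d\mu=O(1/R),
\]
whereas the left hand side tends to $c\cdot\int f_0\,dx$.
\end{remark}

\begin{remark}
We do not prove that the speed at infinity in Theorem \ref{th:main} equals $|U|$. The corresponding question for steady flows with large data is listed as open in \cite{GKR}. Nor do we treat the rough noises of \cite{BF}, for which \eqref{energy} is not available.
\end{remark}

\section{The limit of vanishing damping}
Proposition \ref{pro:key} applies to the damped equation on the time interval $[0,1/\gamma]$. This is enough to bound its invariant measures uniformly in $\gamma$.

\begin{theorem}\label{th:limit}
Assume {\bf(F)}, {\bf(G1)}, {\bf(G2)}. For each $\gamma\in(0,2^{-10}]$ equation \eqref{sns} has an invariant measure $\mu_\gamma$ with $\mu_\gamma(H)=1$. Every such measure satisfies
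\begin{equation}\label{unif}
\int\big(\|v\|_V^2+\gamma\|v\|^2\big)\,d\mu_\gamma\le C
\end{equation}
with $C$ independent of $\gamma$. Every sequence $\gamma_j\to0$ has a subsequence along which $\mu_{\gamma_j}\Rightarrow\mu$, where $\mu$ is invariant for \eqref{sns} with $\gamma=0$.
\end{theorem}
\begin{proof}
Existence for fixed $\gamma>0$ is known in closely related settings \cite{BF,BMO}; we recall the argument. For $v_0\in H$, \eqref{energy} and \eqref{fV} give
\[
\frac d{dt}\E\|v\|^2+\gamma\,\E\|v\|_{H^1}^2\le C/\gamma .
\]
So the time averages of $\E\|v\|_{H^1}^2$ are bounded. Lemma \ref{lem:comp} and Theorem \ref{th:wp} then yield an invariant measure concentrated on $H$, as in the proof of Theorem \ref{th:main}. If $\mu_\gamma$ is any invariant measure on $H$, the same inequality gives
\[
\int\min(\|v\|^2,\Lambda)\,d\mu_\gamma\le\int\min\big(e^{-\gamma t}\|v\|^2+C\gamma^{-2},\Lambda\big)\,d\mu_\gamma .
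\]
Letting $t\to\infty$ and then $\Lambda\to\infty$, we see that $\int\|v\|^2d\mu_\gamma<\infty$.

Apply Proposition \ref{pro:key}, with $U=0$ and $T=1/\gamma$, to the stationary solution of law $\mu_\gamma$. For this solution
\[
\Gamma=1+\int\big(\|\nabla v\|^2+\gamma\|v\|^2\big)\,d\mu_\gamma .
\]
By stationarity the terms $\E\|y(t)\|^2$ and $\E\|y(0)\|^2$ in \eqref{energy} cancel. Using \eqref{fV} and \eqref{key1} we obtain
\[
\Gamma\le C+C\int\|v\|_V\,d\mu_\gamma\le C\,\Gamma^{1/2}.
\]
Thus $\Gamma\le C$, and \eqref{key1} gives \eqref{unif}.

By Lemma \ref{lem:comp}, $\mu_{\gamma_j}\Rightarrow\mu$ along a subsequence. Let $\phi$ be bounded and Lipschitz on $H_\kappa$. By Theorem \ref{th:wp} i), $P_t^{\gamma_j}\phi\to P_t\phi$ uniformly on balls of $V$. Together with \eqref{unif} and the invariance of $\mu_{\gamma_j}$, this gives
\[
\int(P_t\phi-\phi)\,d\mu_{\gamma_j}=\int\big(P_t\phi-P_t^{\gamma_j}\phi\big)\,d\mu_{\gamma_j}\longrightarrow0 .
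\]
Since $P_t\phi-\phi\in\mathcal C$, the left hand side converges to $\int(P_t\phi-\phi)\,d\mu$ by \eqref{restr}. Hence $\mu$ is invariant for the undamped equation.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Am} C.~J. Amick, On Leray's problem of steady Navier-Stokes flow past a body in the plane, \emph{Acta Math.} 161 (1988), 71--130.

\bibitem{BF} Z. Brze\'zniak and B. Ferrario, Stationary solutions for stochastic damped Navier-Stokes equations in $\R^d$, \emph{Indiana Univ. Math. J.} 68 (2019), 105--138.

\bibitem{BL} Z. Brze\'zniak and Y. Li, Asymptotic compactness and absorbing sets for 2D stochastic Navier-Stokes equations on some unbounded domains, \emph{Trans. Amer. Math. Soc.} 358 (2006), 5587--5629.

\bibitem{BMO} Z. Brze\'zniak, E. Motyl and M. Ondrej\'at, Invariant measure for the stochastic Navier-Stokes equations in unbounded 2D domains, \emph{Ann. Probab.} 45 (2017), 3145--3201.

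\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, Compensated compactness and Hardy spaces, \emph{J. Math. Pures Appl.} 72 (1993), 247--286.

\bibitem{CET} P. Constantin, W. E and E.~S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994), 207--209.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989), 511--547.

\bibitem{Fl} F. Flandoli, Dissipativity and invariant measures for stochastic Navier-Stokes equations, \emph{NoDEA} 1 (1994), 403--423.

\bibitem{GP} I. Gallagher and F. Planchon, On global infinite energy solutions to the Navier-Stokes equations in two dimensions, \emph{Arch. Ration. Mech. Anal.} 161 (2002), 307--337.

\bibitem{GW} D. Gilbarg and H.~F. Weinberger, Asymptotic properties of steady plane solutions of the Navier-Stokes equations with bounded Dirichlet integral, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 5 (1978), 381--404.

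\bibitem{GKR} J. Guillod, M. Korobkov and X. Ren, Existence and uniqueness for plane stationary Navier-Stokes flows with compactly supported force, \emph{Comm. Math. Phys.} 397 (2023), 729--762.

\bibitem{KPR} M. Korobkov, K. Pileckas and R. Russo, On convergence of arbitrary $D$-solution of steady Navier-Stokes system in 2D exterior domains, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 385--407.

\bibitem{KZ} M. Korobkov and Z. Zhuang, Sharp basic velocity estimates for the plane steady Navier-Stokes equations through vorticity, arXiv:2609.30844.

\bibitem{Li} S. Liang, Uniqueness of invariant measures for stochastic damped anisotropic Navier-Stokes equations, arXiv:2601.20616.

\bibitem{LP} P.-L. Lions and B. Perthame, Lemmes de moments, de moyenne et de dispersion, \emph{C. R. Acad. Sci. Paris S\'er. I} 314 (1992), 801--806.

\bibitem{LR} W. Liu and M. R\"ockner, \emph{Stochastic Partial Differential Equations: An Introduction}, Springer, 2015.

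\bibitem{MS} B. Maslowski and J. Seidler, On sequentially weakly Feller solutions to SPDE's, \emph{Rend. Lincei Mat. Appl.} 10 (1999), 69--78.

\bibitem{MeSr} J.-L. Menaldi and S.~S. Sritharan, Stochastic 2-D Navier-Stokes equation, \emph{Appl. Math. Optim.} 46 (2002), 31--53.

\bibitem{Mo} C.~S. Morawetz, Time decay for the nonlinear Klein-Gordon equation, \emph{Proc. Roy. Soc. London Ser. A} 306 (1968), 291--296.

\bibitem{NZ} V. Nersesyan and M. Zhao, Polynomial mixing for the white-forced Navier-Stokes system in the whole space, arXiv:2410.15727.

\bibitem{Sc} B. Schmalfuss, Qualitative properties for the stochastic Navier-Stokes equation, \emph{Nonlinear Anal.} 28 (1997), 1545--1563.

\bibitem{St} E.~M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.
\end{thebibliography}

\end{document}
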